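# Bounded irrationality of degenerations of klt Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Birkar–Loginov conjecture on degenerations of klt Fano varieties in every dimension. If $D$ is the reduction of an irreducible fibre of a klt Fano fibration $X\to Z$ over a curve and $(X,tD)$ is log canonical, then the degree of irrationality of $D$ is bounded in terms of $\dim X$ and $t$. We also bound the irrationality of boundary divisors on log Calabi–Yau fibrations with rationally connected fibres over bases of klt type, when the image of the divisor has codimension at most four. In arbitrary codimension we show that the divisor is dominated by a variety of bounded irrationality.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic zero. For a finitely generated field extension $L/K$ put
$$\operatorname{irr}(L/K)=\min\,[L:K(x_1,\dots,x_r)],\qquad \operatorname{uirr}(L/K)=\min_{L'\supseteq L}\operatorname{irr}(L'/K).$$
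The first minimum is over transcendence bases of $L/K$, and the second is over finitely generated extensions $L'/L$. We write $\operatorname{irr}(V/T)$ for $\operatorname{irr}(k(V)/k(T))$, and similarly for $\operatorname{uirr}$. When $T$ is a point, these are the degree of irrationality $\operatorname{irr}(V)$ and its unirational variant from [BDELU].

Birkar and Loginov asked the following.

**Question A** ([BL, Question 1.4]). Fix $d$ and $t>0$. Let $(X,B)\to Z$ be a Fano type log Calabi–Yau fibration with $\dim X=d$. Let $D$ be a component of $B$ with coefficient $\ge t$ that is contracted to a point. Is there a rational map $D\dashrightarrow C$ with rationally connected general fibres, where $C$ is smooth projective and $\operatorname{irr}(C)$ is bounded?

The case of degenerations is the form of the conjecture studied by Birkar and Qu.

**Question B** ([BQ1, Question 1.2]). Does the same conclusion hold when $X\to Z$ is a klt Fano fibration over a smooth curve, $\dim X=d$, $D$ is the reduction of an irreducible fibre, and $(X,tD)$ is lc?

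### Previous results

- Birkar and Loginov answered Question A for $d=2$, and for $d=3$ with $\dim Z\ge1$ [BL, Theorems 1.3 and 1.5]. They left open the case $d=3$, $\dim Z=0$.
- Birkar and Qu answered Question B when the generic fibre is $\epsilon$-lc, with a bound depending on $\epsilon$ [BQ1, Theorem 1.3]. This hypothesis makes the general fibres bounded, whereas klt Fano varieties are unbounded.
- The *Stein degree* of a divisor $S$ over its image $T$ is the degree of the algebraic closure of $k(T)$ in $k(S)$. For boundary divisors on Fano type fibrations, it was bounded by Birkar and Qu when $\operatorname{codim}T\le1$ [BQ2, BQ3], and by Jiang and Qu in any codimension [JQ]. It equals $1$ when $T$ is a point, so these results do not address either question directly.

To my knowledge, both questions were open for every $d\geq4$.

### New results

**Theorem 1.** In the situation of Question B, $\operatorname{irr}(D)$ is bounded in terms of $d$ and $t$ alone. In particular, Question B has a positive answer in every dimension, with $C$ a resolution of $D$.

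A normal variety $Z$ is *of klt type* if $(Z,\Gamma)$ is klt for some $\Gamma$. We write $a(\cdot)$ for log discrepancies.

**Theorem 2.** For every $d$ and $t\in(0,1]$ there is an $N=N(d,t)$ with the following property. Let $(X,B)\to Z$ be a log Calabi–Yau fibration with $\dim X\le d$. Assume that its geometric generic fibre is rationally connected and that $Z$ is of klt type. Let $S$ be a prime divisor over $X$ with $a(S,X,B)\le1-t$, and let $T$ be its centre on $Z$. Then:

1. $\operatorname{uirr}(S/T)\le N$;
2. if $\operatorname{codim}_ZT\le4$, then $\operatorname{irr}(S/T)\le N$.

Both assumptions hold when $X$ is of Fano type over $Z$.

**Corollary 3.** Question A has a positive answer for every $d$ when $\dim Z\le4$. In particular, it has a positive answer for $d\le4$. For arbitrary $Z$, every positive-dimensional variety dominated by $D$ has covering gonality at most $N(d,t)$.

The last assertion applies to the base of the maximal rationally connected fibration of $D$. For Fano type fibrations, it answers the covering gonality variant proposed after [BL, Question 1.4]. **I do not settle Question A itself when $\dim Z\ge5$.** Remark 5.3 identifies the step where only $\operatorname{uirr}$ is controlled.

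Theorem 1 has a converse, which generalises [BL, Example 2.3].

**Proposition 4.** Let $V$ be a variety of dimension $m\ge1$ with $\operatorname{irr}(V)=\delta$. There is a klt Fano fibration $X\to\mathbb A^1$ of dimension $m+2$ with an integral fibre $D$ birational to $V\times\mathbb P^1$, such that $(X,\frac1\delta D)$ is lc.

### Method

The Stein degree papers [BQ2, BQ3, JQ] factor a fibration by the minimal model program, pass the singularity condition to the base by the canonical bundle formula, and multiply bounds along the resulting tower of residue fields. We show that this scheme controls the whole residue field extension, and not only its algebraic part.

The first step treats bounded generic fibres (§3). There every divisor of log discrepancy $<1$ is a monomial valuation in a coordinate system of bounded degree. The use of toroidal models in this step follows [BQ1]. The induction on relative dimension is in §4.

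For centres of higher codimension (§5) we use the key idea of [JQ]: place the centre of $S$ inside a plt divisor $E$, and apply adjunction to a component of $S\cap E$. That component alone does not control the irrationality of $S$. We therefore choose $E$ so that the centre of $S$ also grows in dimension, which makes a second induction possible.

## 2. Conventions and tools

Varieties are quasi-projective, and contractions are projective.

A *CY fibration* $(X,B,\mathbf M)\to Z$ consists of a contraction $X\to Z$ of normal varieties and a generalised lc pair [BZ] with rational coefficients, such that $B\ge0$, $\mathbf M$ is nef over $Z$, and $K_X+B+\mathbf M_X\sim_{\mathbb Q}0/Z$. We omit $\mathbf M$ when it is zero. The fibration is *RC* if its geometric generic fibre is rationally connected. Birational contractions count as RC.

Rational coefficients suffice for Theorem 2. Indeed, a real lc boundary $B$ with $K_X+B\sim_{\mathbb R}0/Z$ is a convex combination of rational ones with the same properties, and one of these still satisfies $a(S)\le1-t$. We also take $t$ rational.

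A *$t$-place* of a pair on $X$ is either a prime divisor $S$ over $X$ with log discrepancy $\le1-t$, or the trivial valuation of $k(X)$. Its residue field is $k(S)$, so $k(S)=k(X)$ in the trivial case. If $X\to Z$ is dominant, the restriction of $S$ to $k(Z)$ is trivial or a multiple of a divisorial valuation. We denote the corresponding place by $S_Z$. Then $k(S_Z)\subseteq k(S)$.

We use the following known results.

**(T1) The minimal model program** [BCHM]. Given a klt pair and finitely many exceptional divisors of log discrepancy $\le1$, some $\mathbb Q$-factorial model extracts exactly these divisors. A klt MMP with scaling terminates if the base is birational to the variety. It ends with a Mori fibre space if the log canonical divisor is not relatively pseudo-effective. On a $\mathbb Q$-factorial variety of Fano type over $Z$, every divisor has a terminating MMP, and Fano type is preserved. Generalised lc pairs have $\mathbb Q$-factorial dlt models [BZ, Lemma 4.5].

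**(T2) Fano type contractions.** If $X\to Z$ is a contraction of Fano type, then it is RC [Zh], and $Z$ is of klt type (see [JQ, Lemma 2.4]).

**(T3) The canonical bundle formula** ([FS]; see also [BQ3, Theorem 2.39]). Suppose a CY fibration $(X,B,\mathbf M)\to Z$ factors through contractions $X\to Y\to Z$. Then there is a CY fibration $(Y,B_Y,\mathbf N)\to Z$, where $B_Y$ is the discriminant. If $S$ is a divisor over $X$ with $\operatorname{ord}_S|_{k(Y)}=e\cdot\operatorname{ord}_{S_Y}$ and $e\ge1$, the definition of the discriminant gives
$$a(S_Y,Y,B_Y,\mathbf N)\le a(S,X,B,\mathbf M)/e.$$
Thus $t$-places restrict to $t$-places.

**(T4) Complements** [B1, Theorems 1.7 and 1.8]. Given $d$ and a rational $b\in(0,1)$, there is an $n$ with the following property. Let $X$ be of Fano type over $Z$ with $\dim X\le d$. Let $(X,G)$ be lc with coefficients in $\{0,b\}$ and with $-(K_X+G)$ nef over $Z$. Then, over a neighbourhood of any given point of $Z$, there is $B\ge G$ with $(X,B)$ lc and $n(K_X+B)\sim0$.

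**(T5) Boundedness** [B2, Theorem 1.1]. Terminal Fano varieties of fixed dimension form a bounded family.

**(T6) Toroidalisation** [ADK, Theorem 1.1]. Let $\overline{\mathcal U}\to\overline H$ be a dominant morphism of projective varieties, and let $\mathcal U\subseteq\overline{\mathcal U}$ be open and dense. After projective birational modifications of source and target, the morphism becomes a toroidal morphism $(\mathcal X,\mathcal D)\to(M,\Sigma)$ of smooth snc pairs, such that $\mathcal X\setminus\mathcal D$ is an open subset of $\mathcal U$. In characteristic zero such a morphism is log smooth.

**(T7) Plt blow-ups** ([Xu, Lemma 1], [JQ, Lemma 2.10]). Let $(Z,\Delta)$ be klt, and let $T$ be a subvariety of codimension $\ge2$. After shrinking $Z$ around the generic point of $T$, there is a birational contraction $\pi\colon Y\to Z$ whose exceptional locus is a $\mathbb Q$-Cartier prime divisor $E=\pi^{-1}(T)$. Moreover, $(Y,E+\pi_*^{-1}\Delta)$ is plt, and $-(K_Y+E+\pi_*^{-1}\Delta)$ is ample over $Z$.

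**(T8) The birational Stein degree bound** [JQ, Theorem 1.1]. Let $(Z,\Delta)$ be klt of dimension $\le d$. Let $S$ be a divisor over $Z$ with $a(S,Z,\Delta)\le1-t$ and centre $T$. Then the algebraic closure of $k(T)$ in $k(S)$ has degree over $k(T)$ bounded in terms of $d$ and $t$. This is the cited theorem applied to an extraction of $S$.

We need two elementary lemmas.

**Lemma 2.1.** Let $K\subseteq L\subseteq F$ be finitely generated extensions of characteristic zero.

1. $\operatorname{irr}(F/K)\le\operatorname{irr}(F/L)\operatorname{irr}(L/K)$, and the same inequality holds for $\operatorname{uirr}$.
2. $\operatorname{uirr}(L/K)\le\operatorname{uirr}(F/K)$.
3. If $L/K$ has transcendence degree one, then $\operatorname{irr}(L/K)=\operatorname{uirr}(L/K)$.

*Proof.* (1) For transcendence bases $x$ of $L/K$ and $y$ of $F/L$, we have $[F:K(x,y)]=[F:L(y)]\,[L:K(x)]$. This proves the claim for $\operatorname{irr}$.

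For $\operatorname{uirr}$, choose $F'\supseteq F$ and $y$ with $[F':L(y)]=\operatorname{uirr}(F/L)$. Choose $L'\supseteq L$ computing $\operatorname{uirr}(L/K)$. A compositum of $F'$ and $L'(y)$ over $L(y)$ contains $F$ and has degree at most $[F':L(y)]$ over $L'(y)$. Now apply the claim for $\operatorname{irr}$.

(2) This is immediate from the definition.

(3) Let $L\subseteq L'$ with $[L':K(x_1,\dots,x_r)]=\delta$. Choose a model of $L'$ that is finite étale over an open subset of $\mathbb A^r_K$ and maps to the regular projective curve $\Gamma$ with function field $L$. Since $K$ is infinite, the preimage of a general $K$-line has a component dominating $\Gamma$. Hence there are a finite cover $\rho\colon\Gamma'\to\Gamma$ of regular projective curves and a function $g$ with $[K(\Gamma'):K(g)]\le\delta$.

The coefficients of the characteristic polynomial of $g$ over $L$ have polar divisors bounded by $\rho_*(g)_\infty$. This divisor has degree at most $\delta$ over $K$. Some coefficient $h$ is transcendental over $K$, because $g$ is. Thus $[L:K(h)]\le\delta$. ∎

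**Lemma 2.2.** Let $S$ be a $t$-place of a CY fibration $(X,B,\mathbf M)\to Z$, with $X$ of Fano type over $Z$. Then $S$ is a $t/2$-place of a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample over $Z$. This includes the case where $X=Z$ is of klt type.

*Proof.* Choose a klt pair $(X,\Gamma)$ with $A=-(K_X+\Gamma)$ ample over $Z$. Let $\phi\colon W\to X$ be a log resolution on which $\mathbf M$ descends. Let $B_W$ and $\Gamma_W$ be the crepant pullbacks. For small rational $\epsilon>0$ put $\Theta=(1-\epsilon)B_W+\epsilon\Gamma_W$. Then $(W,\Theta)$ is sub-klt and has $S$ as a $t/2$-place.

The divisor $(1-\epsilon)\mathbf M_W+\frac\epsilon2\phi^*A$ is nef and big over $Z$. It is therefore $\mathbb Q$-linearly equivalent over $Z$ to some $G\ge0$ with $(W,\Theta+G)$ sub-klt. Since
$$K_W+\Theta+G\sim_{\mathbb Q}-\tfrac\epsilon2\phi^*A\ /Z,$$
we can take $\Delta=\phi_*(\Theta+G)$. ∎

## 3. Bounded generic fibres

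**Proposition 3.1.** Let $\mathcal U\to H$ be a morphism of quasi-projective $k$-schemes. There is an $N$ with the following property.

Let $(X,B)\to Z$ be a CY fibration and put $K=k(Z)$. Suppose that $U=X_K\setminus\operatorname{Supp}B$ is $K$-isomorphic to the fibre of $\mathcal U$ over a $K$-point of $H$. Let $S$ be the trivial valuation, or a divisor over $X$ with $a(S,X,B)<1$. Then $\operatorname{irr}(S/S_Z)\le N$.

*Proof.* **Step 1: a finite list of coordinate systems.** By Noetherian induction we may assume that $H$ is integral, and it suffices to treat $K$-points of a dense open subset of $H$.

The variety $U$ is geometrically integral. If the generic fibre of $\mathcal U\to H$ is not geometrically integral, then no fibre over some dense open subset is, and there is nothing to prove. So we may assume that $\mathcal U$ is a variety with geometrically integral fibres of dimension $r$.

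Compactify $\mathcal U\to H$ and apply (T6), obtaining $(\mathcal X,\mathcal D)\to(M,\Sigma)$. Shrink $H$ so that it is identified with an open subset of $M\setminus\Sigma$ over which $\mathcal X\setminus\mathcal D$ has nonempty fibres.

The sheaf $\Omega^1_{\mathcal X/M}(\log)$ is locally free of rank $r$. It is locally generated by forms $d\log z$ with $z$ invertible outside $\mathcal D$. Hence there are a finite open cover $\{\mathcal X_\alpha\}$ and units $z^\alpha_1,\dots,z^\alpha_r$ on $\mathcal X_\alpha\setminus\mathcal D$ whose logarithmic differentials form a basis on $\mathcal X_\alpha$. These units define étale morphisms
$$\mathcal X_\alpha\setminus\mathcal D\longrightarrow\mathbb G_m^r\times(M\setminus\Sigma).$$
Let $N$ bound the degrees of all their fibres.

After base change to the given $K$-point, the generic point of $X$ lies in at least one of these charts. For any such chart,
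$$[k(X):K(z_1^\alpha,\dots,z_r^\alpha)]\le N.\tag{3.1}$$
This settles the trivial valuation. From now on $S$ is a divisor.

**Step 2: $S$ is an lc place of a toroidal model.** Shrink $Z$ around the generic point of the centre of $S$ so that $m(K_X+B)\sim0$ for some $m>0$. There is then a rational $m$-canonical form $\theta$ such that
$$a(F,X,B)=1+\tfrac1m\operatorname{ord}_F\theta$$
for every divisorial valuation $F$ of $k(X)$ that has a centre on $Z$.

Choose a smooth variety $Z'$ with a birational morphism to $Z$, not necessarily proper, and a divisor $R\subset Z'$ as follows. If $S_Z$ is trivial, then $R=\emptyset$. Otherwise $R=S_Z$ is a smooth prime divisor with equation $\tau$. Since $M$ is proper, after shrinking $Z'$ the $K$-point extends to a morphism $Z'\to M$ sending $Z'\setminus R$ into $H$. This is a morphism of log schemes $(Z',R)\to(M,\Sigma)$.

Let $X'$ be the fibre product of $(\mathcal X,\mathcal D)$ and $(Z',R)$ over $(M,\Sigma)$ in fine saturated log schemes. We use its standard properties [Ka, Og].

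- It is finite over the ordinary fibre product, hence proper over $Z'$.
- It is log smooth over $(Z',R)$, and $\Omega^1_{X'/Z'}(\log)$ is the pullback of $\Omega^1_{\mathcal X/M}(\log)$.
- It is therefore normal and toroidal. If $D'$ is its reduced boundary, then $(X',D')$ is lc, and $\mathcal O(K_{X'}+D')=\det\Omega^1_{X'}(\log)$ is invertible.

The dense open set $X'\setminus D'$ equals $(\mathcal X\setminus\mathcal D)\times_M(Z'\setminus R)$. It is smooth over $Z'\setminus R$, and its generic fibre is a dense open subset of $U$. So $X'$ is irreducible and birational to $X$ over $Z$.

Put $B'=-\frac1m\operatorname{div}_{X'}\theta$. Its coefficients are at most $1$, because $(X,B)$ is lc. A horizontal prime divisor not contained in $D'$ is a divisor of $U$, so it has coefficient $0$ in $B'$. A vertical component of $B'$ not contained in $D'$ has image missing the generic point of $R$, or of $Z'$ when $R=\emptyset$. Remove these finitely many images from $Z'$. Then $B'\le D'$.

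By properness $S$ has a centre on $X'$, and
$$0\le a(S,X',D')\le a(S,X',B')=a(S,X,B)<1.$$
Since $K_{X'}+D'$ is Cartier, $a(S,X',D')$ is an integer. Hence it is $0$.

**Step 3: $S$ is monomial.** Choose $\alpha$ such that the generic point of the centre of $S$ on $X'$ maps into $\mathcal X_\alpha$. Write $z_i=z_i^\alpha$. Choose $y_1,\dots,y_s$ in the valuation ring of $S_Z$ whose residues form a transcendence basis of $k(S_Z)/k$. In what follows, omit $\tau$ if $R=\emptyset$. The form
$$\omega=dy_1\wedge\dots\wedge dy_s\wedge d\log\tau\wedge d\log z_1\wedge\dots\wedge d\log z_r$$
generates $\mathcal O(K_{X'}+D')$ at the generic point of the centre of $S$. By Step 2, $\operatorname{ord}_S\omega=-1$.

Let $\Lambda$ be the free abelian group of Laurent monomials in $\tau,z_1,\dots,z_r$. The homomorphism $\operatorname{ord}_S\colon\Lambda\to\mathbb Z$ is nonzero, since otherwise $\omega$ would be regular along $S$. Choose a basis $q_0,q_1,\dots,q_l$ of $\Lambda$ such that $q_1,\dots,q_l$ is a basis of the kernel. The residue of $\omega$ along $S$ is
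$$\pm\operatorname{ord}_S(q_0)\;d\bar y_1\wedge\dots\wedge d\bar y_s\wedge d\log\bar q_1\wedge\dots\wedge d\log\bar q_l .$$
It is nonzero, so $\bar q_1,\dots,\bar q_l$ are algebraically independent over $k(S_Z)$.

Take a nonzero polynomial $\sum c_Iz^I$ with $c_I\in K$, and divide it by one of its terms of least order along $S$. The residues of the resulting terms of order zero are distinct Laurent monomials in the $\bar q_i$, multiplied by nonzero elements of $k(S_Z)$. They cannot cancel. It follows that the residue field of $\operatorname{ord}_S$ on $K(z_1,\dots,z_r)$ is exactly the purely transcendental extension $k(S_Z)(\bar q_1,\dots,\bar q_l)$.

A residue degree is at most the degree of the field extension. So (3.1) gives
$$[k(S):k(S_Z)(\bar q_1,\dots,\bar q_l)]\le N.\qquad∎$$

## 4. Rationally connected fibres

**Theorem 4.1.** Let $S$ be a $t$-place of an RC CY fibration $(X,B,\mathbf M)\to Z$ with $\dim X\le d$. Then $\operatorname{irr}(S/S_Z)$ is bounded in terms of $d$ and $t$.

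*Proof.* Fix $d$. We use induction on $r=\dim X-\dim Z$, for all $t$ simultaneously. For $r=0$ the invariant equals $1$. Let $r>0$, and let $N'(t)$ be a bound for all smaller relative dimensions.

**Step 1: a terminal Mori fibre space.** Pass to a $\mathbb Q$-factorial dlt model, so that $X$ is klt. By the negativity lemma, $a(F,X,B,\mathbf M)\le a(F,X,0)$ for every divisor $F$ over $X$. Hence the crepant boundary on a $\mathbb Q$-factorial terminalisation of $X$ is effective.

The geometric generic fibre of this terminalisation is terminal and uniruled. So its canonical divisor is not pseudo-effective over $Z$. A $K$-MMP over $Z$ ends with a Mori fibre space
$$X^+\longrightarrow Y\longrightarrow Z,$$
where $X^+$ is terminal and $\mathbb Q$-factorial. All steps are crepant for the Calabi–Yau structure. Thus $S$ is a $t$-place of the induced CY fibration $(X^+,B^+,\mathbf M)\to Z$.

Suppose that $\dim Y>\dim Z$. Both $X^+\to Y$ and $Y\to Z$ are RC, and both have relative dimension less than $r$. By (T3), $S_Y$ is a $t$-place of a CY fibration on $Y\to Z$. Lemma 2.1 gives
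$$\operatorname{irr}(S/S_Z)\le\operatorname{irr}(S/S_Y)\operatorname{irr}(S_Y/S_Z)\le N'(t)^2 .$$

Otherwise $Y\to Z$ is birational. Replacing $X\to Z$ by $X^+\to Y$ does not change the extension $k(S)/k(S_Z)$. We may therefore assume that $X$ is $\mathbb Q$-factorial and of Fano type over $Z$.

**Step 2: a bounded complement that retains $S$.** Put $b=t/2$, and take $\Delta$ from Lemma 2.2. If $S$ is exceptional over $X$, let $X_1\to X$ be a $\mathbb Q$-factorial model extracting only $S$. Otherwise let $X_1=X$. The crepant pullback $(X_1,\Delta_1)$ is klt, and $-(K_{X_1}+\Delta_1)$ is nef and big over $Z$. So $X_1$ is of Fano type over $Z$, and there is a klt boundary $\Delta_1'\ge\Delta_1$ with $K_{X_1}+\Delta_1'\sim_{\mathbb Q}0/Z$.

Put $G_1=bS$, or $G_1=0$ if $S$ is trivial. Then $G_1\le\Delta_1$, so $-(K_{X_1}+G_1)$ is big over $Z$. An MMP for this divisor over $Z$ gives a pair $(X_2,G_2)$ with $-(K_{X_2}+G_2)$ nef over $Z$. This pair is klt, because $G_2$ is at most the pushforward of $\Delta_1'$.

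An MMP for $-(K_{X_1}+G_1)$ does not increase the log discrepancies of $(X_1,G_1)$. So $S$ is a $b$-place of $(X_2,G_2)$.

Apply (T4) at a point of the centre of $S$ on $Z$, and shrink $Z$. We obtain an lc pair $(X_2,B_2)$ having $S$ as a $b$-place, with $n(K_{X_2}+B_2)\sim0$ for some $n=n(d,t)$.

**Step 3: conclusion.** Apply the construction of Step 1 to $(X_2,B_2)\to Z$. It gives a new terminal Mori fibre space $X^+\to Y\to Z$, and now $n(K_{X^+}+B^+)\sim0$. If $\dim Y>\dim Z$, we obtain the bound $N'(b)^2$ as before.

Otherwise the generic fibre $F$ of $X^+\to Z$ is a geometrically terminal Fano variety over $K=k(Z)$. The divisor $nB^+|_F$ is an effective integral divisor linearly equivalent to $-nK_F$. By (T5), a fixed multiple of $-K_F$ is very ample of bounded degree over $\overline K$, and hence over $K$.

So $F$ and $\operatorname{Supp}B^+|_F$ are geometrically reduced equidimensional subschemes of bounded degree in a fixed projective space over $K$. They define a $K$-point of a fixed finite type subscheme $H$ of a product of two Hilbert schemes. Let $\mathcal U\to H$ be the complement of the second universal subscheme in the first. This family depends only on $d$ and $t$, so Proposition 3.1 completes the proof. ∎

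**Proof of Theorem 1.** Decrease $t$ to a positive rational number. A multiple of $D$ is a fibre, so $-(K_X+tD)$ is ample over $Z$. Choose a general effective $A\sim_{\mathbb Q}-(K_X+tD)/Z$ with small coefficients. Then $(X,tD+A)\to Z$ is a CY fibration, and it is RC by (T2). The divisor $D$ is a $t$-place, and $k(D_Z)=k$ because $Z$ is a curve. Theorem 4.1 bounds $\operatorname{irr}(D)$. ∎

## 5. Centres of higher codimension

The first lemma is the adjunction step in the proof of [JQ, Lemma 4.1]. We include the argument.

**Lemma 5.1.** Let $(Y,E+G)$ be a $\mathbb Q$-factorial plt pair with $E=\lfloor E+G\rfloor$ prime. Write $K_E+G_E=(K_Y+E+G)|_E$. Let $S$ be a $t$-place of $(Y,E+G)$ whose centre $C$ lies in $E$. Then $C$ is the centre of a $t$-place $P$ of the klt pair $(E,G_E)$.

*Proof.* If $C=E$, take $P$ trivial. Otherwise $S$ is exceptional over $Y$. Apply (T1) to $(Y,(1-\epsilon)E+G)$ for small $\epsilon>0$. This gives a $\mathbb Q$-factorial model $\phi\colon Y'\to Y$ extracting only $S$. The crepant pullback $(Y',E'+G'+\beta S)$ of $(Y,E+G)$ is plt, and $\beta\ge t$. In particular $E'$ is normal.

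Since $E$ is $\mathbb Q$-Cartier, $\phi^{-1}(E)=E'\cup S$. The fibre of $\phi$ over the generic point of $C$ is connected and meets both $E'$ and $S$. It therefore meets a component $P$ of $E'\cap S$. This component maps onto $C$. It is a divisor on $E'$, because $S$ is $\mathbb Q$-Cartier.

By the formula for the different [Ko, Theorem 3.36 and §4.1], the coefficient of $P$ in the boundary induced on $E'$ is at least $(m-1+\beta)/m$ for some integer $m\ge1$. This is at least $\beta$. The morphism $E'\to E$ is birational and crepant, so $a(P,E,G_E)\le1-t$. ∎

The next lemma produces a divisor $E$ on which the centre of $S$ has grown. Its proof uses the MMP familiar from [dFKX].

**Lemma 5.2.** Let $(Z,\Delta)$ be klt, and let $S$ be a divisor over $Z$ whose centre $T$ has codimension $\ge2$. After shrinking $Z$ around the generic point of $T$, there are birational contractions $Y\to V\to Z$ and a $\mathbb Q$-factorial plt pair $(Y,E+G)$, with $E=\lfloor E+G\rfloor$ prime, such that:

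1. $a(S,Y,E+G)\le a(S,Z,\Delta)$;
2. the centre $C$ of $S$ on $Y$ lies in $E$, and $\dim C>\dim T$;
3. the image of $C$ in $V$ has dimension $\dim T$;
4. $-(K_Y+E+G)|_E$ is nef and big over the image of $E$ in $V$.

*Proof.* Take the plt blow-up (T7), followed by a small $\mathbb Q$-factorialisation. Denote the resulting plt pair by $(Z_1,E_1+\Delta_1)$. The preimage of $T$ in $Z_1$ is $E_1$. Also, $K_{Z_1}+E_1+\Delta_1$ is the pullback of $K_Z+\Delta$ plus a positive multiple of $E_1$.

If the centre of $S$ on $Z_1$ has dimension greater than $\dim T$, take $(Y,E,G,V)=(Z_1,E_1,\Delta_1,Z)$. Condition (4) holds because $E_1$ maps birationally onto the exceptional divisor of the plt blow-up.

Otherwise replace $(Z,\Delta)$ by $(Z_1,(1-\epsilon)E_1+\Delta_1)$ for small $\epsilon>0$. This preserves the dimension of the centre of $S$ and does not increase its log discrepancy. So we may assume that $Z$ is $\mathbb Q$-factorial.

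Let $\pi\colon Y_0\to Z$ be a log resolution on which $S$ is a divisor. Let $\Theta_0$ be the sum of $\pi_*^{-1}\Delta$ and the reduced exceptional divisor. Then
$$K_{Y_0}+\Theta_0=\pi^*(K_Z+\Delta)+F_0,$$
where $F_0\ge0$ and its support is the whole exceptional divisor.

Run a $(K_{Y_0}+\Theta_0)$-MMP with scaling over $Z$. It terminates, because it is also an MMP for the klt pair $(Y_0,\Theta_0-\epsilon F_0)$. By the negativity lemma it contracts all of $F_0$. The final model is thus small over $Z$, and it equals $Z$ by $\mathbb Q$-factoriality.

Write the steps as $Y_i\to V_i\leftarrow Y_{i+1}$. Let $\Theta_i$ and $F_i$ be the pushforwards to $Y_i$, and let $C_i$ be the centre of $S$ on $Y_i$. The first centre is $S$ and the last is $T$. So for some $i$,
$$\dim C_i>\dim T=\dim C_{i+1}.$$
Put $Y=Y_i$, $V=V_i$ and $C=C_i$. The centres $C_i$ and $C_{i+1}$ have the same image in $V$, which proves (3).

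The divisor $F_i$ is negative on the ray contracted by $Y\to V$. So some component $E$ of $F_i$ is negative on this ray, and $E$ contains every contracted curve. Since $C$ is covered by contracted curves, (2) follows.

Put $G=\Theta_i-E-\epsilon(\lfloor\Theta_i\rfloor-E)$ for small rational $\epsilon>0$. Since $(Y,\Theta_i)$ is $\mathbb Q$-factorial dlt, $(Y,E+G)$ is plt. The divisor $-(K_Y+E+G)$ is ample over $V$, which gives (4). Finally, $E+G\ge\Theta_i-F_i$, and the right side is the crepant pullback of $\Delta$. This gives (1). ∎

**Proof of Theorem 2.** Fix $d$. We use induction on $c=\operatorname{codim}_ZT\le d$, for all $t$ simultaneously and for all $t$-places, including the trivial one. "Bounded" means bounded in terms of $d$ and $t$.

If $c\le1$, then $k(S_Z)=k(T)$ because $Z$ is normal. Theorem 4.1 applies.

Let $c\ge2$. Theorem 4.1 bounds $\operatorname{irr}(S/S_Z)$, so by Lemma 2.1 it suffices to treat $S_Z$. By (T3) with $Y=Z$, and by Lemma 2.2, $S_Z$ is a $t/2$-place of a klt pair $(Z,\Delta)$. After renaming, we may assume that $S$ is a $t$-place of $(Z,\Delta)$.

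Take $Y,V,E,G,C$ from Lemma 5.2. Let $E\to\overline E$ be the contraction in the Stein factorisation of $E\to V$, and let $\overline C\subseteq\overline E$ be the image of $C$. Then $\dim\overline C=\dim T$. We bound the three extensions in the tower
$$k(T)\subseteq k(\overline C)\subseteq k(C)\subseteq k(S).$$

*The bottom extension.* It is algebraic and lies in $k(S)$. Its degree is bounded by (T8).

*The top extension.* The identity $(Y,E+G)\to Y$ is an RC CY fibration with klt base, and $S$ is a $t$-place of it. Since $\operatorname{codim}_YC<c$, induction bounds $\operatorname{uirr}(S/C)$. If $c\le4$, it also bounds $\operatorname{irr}(S/C)$.

*The middle extension.* By Lemma 5.1, $C$ is the centre of a $t$-place $P$ of the klt pair $(E,G_E)$. By Lemma 5.2(4), $E$ is of Fano type over $\overline E$, and there is $A\ge0$ such that $(E,G_E+A)\to\overline E$ is a CY fibration. By (T2), this fibration is RC and $\overline E$ is of klt type.

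The place $P$ is still a $t$-place of this fibration. Its centre on $\overline E$ is $\overline C$, and
$$\operatorname{codim}_{\overline E}\overline C\le\dim E-\dim T=c-1.$$
Induction bounds $\operatorname{uirr}(P/\overline C)$. Since $k(C)\subseteq k(P)$, it also bounds $\operatorname{uirr}(C/\overline C)$. Multiplying the three bounds proves part (1).

For part (2), let $c\le4$. It remains to bound $\operatorname{irr}(C/\overline C)$. There are two cases.

- If $\dim C=\dim T+1$, then $\operatorname{irr}(C/\overline C)=\operatorname{uirr}(C/\overline C)$ by Lemma 2.1(3).
- If $\dim C\ge\dim T+2$, then $\operatorname{codim}_EC\le c-3\le1$. Since $E$ is normal, $k(C)=k(P)$. Induction bounds $\operatorname{irr}(P/\overline C)$.

This proves part (2). ∎

**Proof of Corollary 3.** By (T2), Theorem 2 applies with $S=D$ and $T$ a point. If $\dim Z\le4$, take $C$ to be a resolution of $D$.

In general, any variety $C'$ dominated by $D$ is dominated by a variety that has a dominant rational map of degree at most $N$ to a projective space. If $\dim C'>0$, the preimages of general lines map to curves covering $C'$. Gonality does not increase under nonconstant maps of curves, so these curves have gonality at most $N$. ∎

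**Remark 5.3.** The hypothesis $c\le4$ is needed only to pass from $P$ to its image $C$. The invariant $\operatorname{uirr}$ descends to subfields. I do not know a comparable bound for $\operatorname{irr}$ in transcendence degree at least two.

## 6. Proof of Proposition 4

By the primitive element theorem, $V$ is birational to a hypersurface $\{g=0\}\subset\mathbb P(1^{m+1},e)$ for some $e$. Here $g(x_0,\dots,x_m,y)$ is irreducible, homogeneous of degree $\delta e$, and monic of degree $\delta$ in $y$. Let $u$ have weight $\delta e$, and put
$$X=\{g(x,y)=su\}\subset\mathbb P(1^{m+1},e,\delta e)\times\mathbb A^1_s .$$
The fibre $D=\{s=0\}$ is a cone over $\{g=0\}$. So it is integral and birational to $V\times\mathbb P^1$.

Consider the normal affine hypersurface $\widehat X=\{g=su\}\subset\mathbb A^{m+4}$. Its canonical sheaf is generated by
$$\omega=dx_0\wedge\dots\wedge dx_m\wedge dy\wedge d\log u .$$
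The form $\omega^{\otimes\delta}/g$ defines both of the birational pairs
$$\big(\widehat X,\tfrac1\delta\operatorname{div}g\big)\qquad\text{and}\qquad\big(\mathbb A^{m+2}\times\mathbb P^1_u,\ \tfrac1\delta\operatorname{div}g+\{u=0\}+\{u=\infty\}\big).$$
Since $g$ is monic in $y$, it has multiplicity at most $\delta$ at every point. So the second pair is lc. Every valuation with a centre on $\widehat X$ has a centre on $\mathbb A^{m+2}\times\mathbb P^1$, so the first pair is lc too.

The variety $\widehat X$ is smooth outside $\{g=0\}$, so it is klt. Since $\operatorname{div}s\le\operatorname{div}g$, the pair $(\widehat X,\frac1\delta\operatorname{div}s)$ is lc.

Finally, $X$ is the quotient of $\widehat X\setminus\{x=y=u=0\}$ by $\mathbb G_m$. The action is free outside $\{x=0\}$, which has codimension $m+1\ge2$. Hence $X$ is klt and $(X,\frac1\delta D)$ is lc. By adjunction, $-K_X$ is the relatively ample class $\mathcal O_X(m+1+e)$. ∎
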